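\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,mathrsfs,hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Def}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{Rem*}{Remark}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Se}{Se}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfu}{\mathfrak{u}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
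\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\vo}{\mathbin{\overline{\otimes}}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\fin}{\mathrm{fin}}

\title{Locally compact quantum real forms from $q$-deformed twisted adjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mfg_\tau$ be a real semisimple Lie algebra whose Vogan diagram has no painted vertices, such as $\mathfrak{sl}(2n+1,\R)$, $\mathfrak{sl}(n,\mathbb H)$, $\mathfrak{so}(2n-1,1)$ or $\mathfrak e_{6(-26)}$. For each $0<q<1$ we construct a locally compact quantum group which integrates a quantized enveloping $*$-algebra of $\mfg_\tau$. The latter is the Drinfeld--Jimbo algebra itself for $\mathfrak{so}(2n-1,1)$, and an explicit multiparameter version of it in the other cases.
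\end{abstract}

\maketitle

\section*{Introduction}

Let $U$ be a simply connected compact semisimple Lie group with Lie algebra $\mfu$, and let $\tau$ be an involution of its Dynkin diagram. The corresponding automorphism of $\mfu$ determines a real form
\[
\mfg_\tau=\mfu^\tau\oplus i\mfu^{-\tau}
\]
of $\mfg=\mfu_\C$. In this way one obtains the real forms whose Vogan diagram has no painted vertices \cite{Kna02}. Leaving aside the compact and the complex ones, the simple Lie algebras among them are
\[
\mathfrak{sl}(2n+1,\R),\qquad \mathfrak{sl}(n,\mathbb H),\qquad \mathfrak{so}(2n-1,1),\qquad \mathfrak e_{6(-26)}.
\]

For $0<q<1$, every real form of $\mfg$ has a counterpart as a Hopf $*$-structure on $U_q(\mfg)$ \cite{Twi92}. It is an old problem to integrate these Hopf $*$-algebras to locally compact quantum groups in the sense of Kustermans and Vaes \cite{KV03}. Compact and complex semisimple groups have well understood quantizations \cite{PW90,VY20}. For $SU(1,1)$, Woronowicz showed that the comultiplication does not exist on the operator level \cite{Wor91}, and Koelink and Kustermans, following Korogodsky, overcame this by passing to the normalizer \cite{Kor94,KK03}. To our knowledge, no other simple real form which is neither compact nor complex has been integrated. Our aim is to do so for all the $\mfg_\tau$, allowing in some types a twist on the Cartan part. The main tool is De Commer's determination of the von Neumann algebra and the invariant state of a $q$-deformed twisted adjoint orbit \cite{DC20}.

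We illustrate the problem and the method for $\mfg_\tau=\mathfrak{sl}(3,\R)$. The Hopf $*$-algebra to be integrated is generated by $e_1,e_2$ and grouplike elements $L_\mu$, with $\mu$ in a lattice. The relations are two Serre relations together with
\[
L_\mu^*=L_{\tau\mu},\qquad L_\mu e_r=q^{(\mu,\alpha_r)}e_rL_\mu,
\]
\[
e_1e_1^*=q^2e_1^*e_1,\qquad e_2e_2^*=e_2^*e_2,\qquad e_1e_2^*-q^{-2}e_2^*e_1=\frac{L_{2\alpha_1}-1}{q-q^{-1}}.
\]
The unitary $L_{\varpi_1-\varpi_2}$ rescales $e_1$ by $q$, so $e_1$ is either zero or unbounded. A direct approach would therefore have to find good closed extensions of sums such as
\[
\Delta(e_2)=e_2\otimes1+L_{2\varpi_2}\otimes e_2,
\]
and then construct Haar weights.

We start instead from a twisted adjoint orbit of $SU_q(3)$. By \cite{DC20} its von Neumann algebra is $B(H)\vo L^\infty(\mathbb T)$. That there is just one summand mirrors the fact that $SL(3,\R)$ has one open orbit on the complex flag variety, whereas $SU(1,1)$ has two. A crossed product by the circle turns this algebra into a type $I$ factor, and any coaction on a type $I$ factor gives rise to a new locally compact quantum group \cite{DC11a}. The work lies in recognizing it. The trace formula for the invariant state shows that finite rank operators can be differentiated along the coaction, and this produces the operators $e_r$. The same formula gives a cut-off estimate, from which it follows that the $e_r$ and $L_\mu$ generate the group von Neumann algebra.

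In general, the Hopf $*$-algebra depends on an auxiliary projection $\Pi$ of the weight space, see Definitions \ref{DefPi} and \ref{DefU}. We denote it by $U_q^\Pi(\mfg_\tau)$. An admissible $\Pi$ always exists. For $\mathfrak{so}(2n-1,1)$ one can take $\Pi$ orthogonal, which gives the one-parameter Drinfeld--Jimbo algebra.

\begin{Theorem*}[Theorem \ref{TheoMain}]
There exists a locally compact quantum group $\bG$ such that every unitary representation $\cE$ of $\bG$ contains a dense subspace $\cE^\infty$ carrying a $*$-representation of $U_q^\Pi(\mfg_\tau)$, with the following properties.
\begin{enumerate}
\item A bounded operator is a $\bG$-intertwiner if and only if it restricts to a module map between these subspaces.
\item Tensor products of representations correspond to the comultiplication of $U_q^\Pi(\mfg_\tau)$.
\item In the regular representation $U_q^\Pi(\mfg_\tau)$ acts faithfully, and the closures of its generators generate the group von Neumann algebra of $\bG$.
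\end{enumerate}
\end{Theorem*}

\begin{Rem*}
\begin{enumerate}
\item Several ideas below come from earlier work. De Commer obtained the Koelink--Kustermans quantum group from an action of $SU_q(2)$ on a type $I$ factor in \cite{DC11c}, and amplified $q$-deformed groups by a torus in \cite{DC18}. The purely algebraic Hopf--Galois relation between the compact form, the orbit algebra and the real form is found in \cite{DCNTY19,DCM20,DC20}. Letting a quantized enveloping algebra act on finite rank operators by commutator formulas is a familiar device in invariant integration, see \cite{KW07}.
\item For the Koelink--Kustermans quantum group, the enveloping algebra does not generate the group von Neumann algebra \cite{GKK10}. In our setting it does.
\item There are other operator algebraic quantizations of real groups, which address different questions. Twisting by dual cocycles such as those of \cite{BGNT21} yields triangular quantum groups. The construction of \cite{DC24} covers all real forms, but produces a coideal and not a quantum group. The recent paper \cite{DCJM26} concerns the totally positive part of split real forms at $|q|=1$.
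\item We do not treat Vogan diagrams with painted vertices, for which the von Neumann algebra of an orbit has several summands. We also leave open whether the twist can be removed for $\mathfrak{sl}(2n+1,\R)$, for $\mathfrak{sl}(n,\mathbb H)$ with $n\geq3$, and for $\mathfrak e_{6(-26)}$.
\end{enumerate}
\end{Rem*}

The paper is arranged as follows. The \emph{first section} introduces the Hopf $*$-algebras $U_q^\Pi(\mfg_\tau)$. The \emph{second section} recalls what we need from \cite{DC20} and proves the cut-off estimate. In the \emph{third section} we amplify an orbit to a type $I$ factor and study its smooth elements. In the \emph{fourth section} we pass to the reflected quantum group and differentiate its representations. In the \emph{fifth section} we divide out a central subgroup and prove the main theorem. The \emph{sixth section} contains examples.

\section{Quantized enveloping algebras of real forms}

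\subsection{The compact form}

Fix $0<q<1$ and a maximal torus $T\subseteq U$. Let $\mfa$ be the Euclidean space spanned by the simple roots $\alpha_r$, $r\in I$. We write $Q\subseteq P$ for the root and weight lattices, $\varpi_r$ for the fundamental weights and $\rho$ for their sum. The inner product is normalized so that $\tau$ is an isometry and the numbers $d_r=(\alpha_r,\alpha_r)/2$ are integers. Put $q_r=q^{d_r}$. Algebraic tensor products are written $\odot$, and inner products are linear in the second variable.

For a family $A=(A_r)_{r\in I}$ in an algebra and $r\neq s$, put
\[
\Se_{rs}(A)=\sum_{k=0}^n(-1)^k\binom nk_{q_r}A_r^{n-k}A_sA_r^k,\qquad n=1-(\alpha_r^\vee,\alpha_s).
\]
These expressions are primitive in the braided sense \cite[Section 1.4]{Lus93}:
\begin{equation}\label{EqPrim}
B_sA_r=q^{(\alpha_r,\alpha_s)}A_rB_s\textrm{ for all }r,s\quad\Longrightarrow\quad \Se_{rs}(A+B)=\Se_{rs}(A)+\Se_{rs}(B).
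\end{equation}

The Hopf $*$-algebra $U_q(\mfu)$ is generated by elements $E_r$ and selfadjoint grouplike elements $K_\omega$, multiplicative in $\omega\in P$, with $\Se_{rs}(E)=0$ and
\begin{equation}\label{EqUq}
K_\omega E_r=q^{(\omega,\alpha_r)}E_rK_\omega,\qquad E_rE_s^*-q^{-(\alpha_r,\alpha_s)}E_s^*E_r=\delta_{rs}\frac{K_{2\alpha_r}-1}{q_r-q_r^{-1}}.
\end{equation}
Its comultiplication satisfies $\Delta(E_r)=E_r\otimes1+K_{\alpha_r}\otimes E_r$. We write $V_\varpi$ for its irreducible type one $*$-representations, $\cO_q(U)$ for the span of their matrix coefficients $U(\xi,\xi')$, and $L^\infty_q(U)\subseteq B(L^2_q(U))$ for the von Neumann algebra of the compact quantum group $U_q$. The cyclic vector of the Haar state is $\xi_h$.

\subsection{The Hopf $*$-algebra $U_q^\Pi(\mfg_\tau)$}

Let $I^*\subseteq I$ contain one vertex from each two-element orbit of $\tau$. The lattice
\[
\Lambda=(1-\tau)P=P\cap\mfa^{-\tau}
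\]
has the basis $\varpi_r-\varpi_{\tau(r)}$, $r\in I^*$. We denote its dual torus by $\Theta$.

\begin{Def}\label{DefPi}
An \emph{integral projection} is an idempotent linear map $\Pi$ of $\mfa$ onto $\mfa^{-\tau}$ with $\Pi(Q)\subseteq\Lambda$.
\end{Def}

An example is
\begin{equation}\label{EqPiEx}
\Pi(\omega)=\sum_{r\in I^*}(\omega,\alpha_r^\vee)(\varpi_r-\varpi_{\tau(r)}).
\end{equation}
From now on $\Pi$ is any integral projection. If $\Pi^t$ is its transpose, then $1-\Pi^t$ projects onto $\mfa^\tau$. Put
\[
\phi=\Pi-\Pi^t,\qquad \Gamma=(1-\Pi^t)P\oplus\Lambda,\qquad \beta_r=(1+\phi)\alpha_r=(1-\Pi^t)\alpha_r+\Pi\alpha_r\in\Gamma.
\]
The lattice $\Gamma$ is $\tau$-stable, and
\begin{equation}\label{EqBeta}
\tau\beta_r=(1-\Pi-\Pi^t)\alpha_r,\qquad \beta_r+\tau\beta_{\tau(r)}=2\alpha_r.
\end{equation}

\begin{Def}\label{DefU}
We define $\sU=U_q^\Pi(\mfg_\tau)$ as the $*$-algebra generated by elements $e_r$ and by elements $L_\mu$, multiplicative in $\mu\in\Gamma$, such that
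\begin{gather}
L_\mu^*=L_{\tau\mu},\qquad L_\mu e_r=q^{(\mu,\alpha_r)}e_rL_\mu,\label{EqR1}\\
e_re_s^*-q^{-(\alpha_r,\tau\beta_s)}e_s^*e_r=\delta_{r,\tau(s)}\frac{L_{2\alpha_r}-1}{q_r-q_r^{-1}},\label{EqR2}\\
\sum_{k=0}^n(-1)^k\binom nk_{q_r}q^{k(\phi\alpha_r,\alpha_s)}e_r^{n-k}e_se_r^k=0,\qquad r\neq s,\quad n=1-(\alpha_r^\vee,\alpha_s).\label{EqR3}
\end{gather}
It is a Hopf $*$-algebra with $\Delta(L_\mu)=L_\mu\otimes L_\mu$ and $\Delta(e_r)=e_r\otimes1+L_{\beta_r}\otimes e_r$.
\end{Def}

The elements $f_r=e_{\tau(r)}^*L_{-(1-\phi)\alpha_r}$ satisfy
\[
[e_r,f_s]=\delta_{rs}\frac{L_{(1+\phi)\alpha_r}-L_{-(1-\phi)\alpha_r}}{q_r-q_r^{-1}}.
\]
So $\sU$ is Reshetikhin's multiparameter form of $U_q(\mfg)$ for the skew-symmetric map $\phi$ \cite{Res90}, and for $\phi=0$ it is the Drinfeld--Jimbo algebra. At $q=1$ the $*$-structure becomes $e_r^*=f_{\tau(r)}$, which is the one defining $\mfg_\tau$.

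\begin{Lem}\label{LemBiIdeal}
A non-zero bi-ideal $\sI\subseteq\sU$ contains $L_\mu-1$ for some $\mu\neq0$.
\end{Lem}

\begin{proof}
The generators $e_r$ and $e_r^*$ have weights $\alpha_r$ and $-\alpha_{\tau(r)}$, and they are skew-primitive with respect to $L_{\beta_r}$ and $L_{\tau\beta_r}$. We have $(\beta_r,\alpha_s)+(\beta_s,\alpha_r)=2(\alpha_r,\alpha_s)$, and the matrix $(\alpha_r,\tau\beta_s)$ is symmetric by \eqref{EqBeta}. Hence $\sU$ is the Hopf algebra of a generic datum of finite Cartan type on two copies of the Dynkin diagram, with $e_r$ linked to $e_{\tau(r)}^*$. By \cite[Theorem 4.3]{AS04} it is pointed, and the first term of its coradical filtration is spanned by the $L_\mu$, $L_\mu e_r$ and $L_\mu e_r^*$.

A non-zero coideal in a pointed coalgebra contains a non-zero skew-primitive element \cite[Corollary 5.4.7]{Mon93}. Since $\sI$ is stable under multiplication and conjugation by the $L_\mu$, it contains some $L_\mu-1$ with $\mu\neq0$, some $e_r$ or some $e_r^*$. In the last two cases we apply \eqref{EqR2}.
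\end{proof}

\section{Twisted adjoint orbits with a single cell}

\subsection{The von Neumann algebra and its invariant state}

We specialize \cite{DC20} to the twisting datum $\nu=(\tau,\epsilon)$ with all $\epsilon_r=1$. The $*$-algebra $\cO_q(Z^\reg)$ is generated by elements $x_r$ and by elements $a_\omega$, multiplicative in $\omega\in P$, with $\Se_{rs}(x)=0$ and
\begin{gather}
a_\omega^*=a_{\tau\omega},\qquad a_\omega x_r=q^{-(\omega+\tau\omega,\alpha_r)}x_ra_\omega,\label{EqZ1}\\
C_{rs}:=x_rx_s^*-q^{-(\alpha_r,\alpha_s)}x_s^*x_r=\frac{\delta_{r,\tau(s)}c_ra_{-\alpha_s}-\delta_{rs}}{q_r-q_r^{-1}}.\label{EqZ2}
\end{gather}
Here $c_r=c_{\tau(r)}$ are positive constants. This is a $U_q(\mfu)$-module $*$-algebra in which $x_r$ has weight $\alpha_r$ and $a_\omega$ has weight $\omega-\tau\omega$, and
\begin{equation}\label{EqInner}
E_r\rhd b=x_rb-(K_{\alpha_r}\rhd b)x_r,\qquad E_r^*\rhd b=x_r^*b-(K_{\alpha_r}\rhd b)x_r^*.
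\end{equation}
The submodule $\cO_q(Z)$ generated by the $a_\varpi$ with $\varpi$ dominant is a $*$-subalgebra, on which the action comes from a right coaction of $\cO_q(U)$ \cite[Section 3]{DC20}.

A \emph{highest weight $*$-representation} of $\cO_q(Z^\reg)$ is a $*$-representation on a pre-Hilbert space with a cyclic vector which is killed by the $x_r$ and is an eigenvector for the $a_\omega$. It is determined by the eigenvalues, which form its highest weight.

\begin{Theorem}[{\cite[Theorems 6.1, 6.5 and 7.5]{DC20}}]\label{TheoDC}
There exists a $\tau$-invariant homomorphism $\lambda\colon P\to\R_{>0}$ for which the following holds.
\begin{enumerate}
\item For each $t\in\Theta$ there is a highest weight $*$-representation $\pi_t$ with highest weight $\omega\mapsto\lambda(\omega)t(\omega-\tau\omega)$, and it is bounded on $\cO_q(Z)$.
\item The $\sigma$-weak closure $M$ of $\cO_q(Z)$ in $\int_\Theta^\oplus\pi_t\,dt$ consists of all decomposable operators.
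\item The coaction extends to an ergodic coaction $\delta_M\colon M\to M\vo L^\infty_q(U)$, whose faithful invariant state is
\[
\varphi(m)=\frac1{\Tr\pi_1(a_\rho)}\int_\Theta\Tr(\pi_t(a_\rho)m_t)\,dt.
\]
\end{enumerate}
\end{Theorem}

In the terminology of \cite{DC20}, the last of the cited theorems provides an orbit and $\lambda$ is its positive highest weight. The other two involve a sum over a set $W_\nu^-$, which has one element here because no $\epsilon_r$ is negative.

\subsection{A concrete model}

Let $H_0$ be the pre-Hilbert space of $\pi=\pi_1$, with highest weight vector $\xi_0$ and completion $H$. All weights of $\cO_q(Z^\reg)$ lie in $Q+\Lambda$, so by uniqueness we may realize $\pi_t$ on $H_0$ as $b\mapsto t(\Pi\wt b)\pi(b)$. After a Fourier transform, the direct integral lives on
\[
\cH=H\otimes\ell^2(\Lambda),\qquad b\mapsto\pi(b)\otimes u_{\Pi\wt b},
\]
where $u_\gamma$ is the shift by $\gamma\in\Lambda$. We drop this representation from the notation, and use the invariant domain $\cD=H_0\odot\C[\Lambda]$. Then $M$ is generated by $B(H)\otimes1$ and the $u_\gamma$.

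Assign to $\pi(x_{r_1}^*\cdots x_{r_n}^*)\xi_0\otimes\delta_\gamma$ the weight $\gamma-(1-\Pi)\sum_i\alpha_{r_i}$. This defines an orthogonal grading, since the eigenvalues of the $\pi(a_\omega)$ determine $\sum_i\alpha_{r_i}$ modulo $\mfa^{-\tau}$. The resulting unitary representation of $T$ on $\cH$ implements the action of $T$ on $M$. Let $k_\omega$ act as $q^{(\omega,\chi)}$ on vectors of weight $\chi$. Then $u_\gamma$ commutes with the $x_r$, and
\[
k_\omega u_\gamma=q^{(\omega,\gamma)}u_\gamma k_\omega,\qquad k_\omega x_r=q^{(\omega,\alpha_r)}x_rk_\omega,\qquad a_\omega=\lambda(\omega)k_{-\omega-\tau\omega}u_{\omega-\tau\omega}.
\]

Let $\kappa_r$ be a positive multiple of $k_{\alpha_r}u_{\Pi\alpha_r}$. Both $\kappa_r\kappa_{\tau(r)}^*$ and $c_ra_{-\alpha_{\tau(r)}}$ are positive multiples of $k_{\alpha_r+\alpha_{\tau(r)}}u_{\alpha_r-\alpha_{\tau(r)}}$, and taking adjoints interchanges $r$ and $\tau(r)$. We can thus normalize the $\kappa_r$ so that
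\begin{equation}\label{EqKappa1}
\kappa_r\kappa_{\tau(r)}^*=c_ra_{-\alpha_{\tau(r)}}.
\end{equation}
The commutation rule for $k_\omega$ and $u_\gamma$ gives
\begin{equation}\label{EqKappa2}
\kappa_s\kappa_r=q^{(\phi\alpha_r,\alpha_s)}\kappa_r\kappa_s,\qquad \kappa_s^*\kappa_r=q^{(\alpha_r,(\Pi+\Pi^t)\alpha_s)}\kappa_r\kappa_s^*.
\end{equation}

We write $\sF$ for the $*$-algebra spanned by the rank one operators $\xi\xi'^*$ with $\xi,\xi'\in\cD$. We write $\sF_0\subseteq M$ for the span of the $\xi\xi'^*\otimes u_\gamma$ with $\xi,\xi'\in H_0$. Both are stable under left and right multiplication by $\cO_q(Z^\reg)$. Since $a_\rho x_r=q_r^{-2}x_ra_\rho$, the formula for $\varphi$ yields
\begin{equation}\label{EqKMS}
\varphi(x_rm)=q_r^{-2}\varphi(mx_r),\qquad \varphi(x_r^*m)=q_r^2\varphi(mx_r^*),\qquad m\in\sF_0.
\end{equation}

\subsection{A cut-off estimate}

Write $a_\rho=\lambda(\rho)q^{2N}$. The operator $N$ has spectrum in $\N$, and its spectral projections $p_k$ lie in $\sF_0$. Put
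\[
y_n=\max(0,1-N/n)\in\sF_0,
\]
so that $y_n\to1$ strongly.

\begin{Lem}\label{LemCut}
Fix $r\in I$ and put $b_n=[x_r,y_n]$. Then $\varphi(b_n^*b_n)\to0$ and $\varphi(b_nb_n^*)\to0$.
\end{Lem}

\begin{proof}
Put $A_k=\varphi(x_r^*x_rp_k)$, which vanishes for $k<d_r$. As $x_r^*p_k=p_{k+d_r}x_r^*$, we obtain from \eqref{EqKMS} that $\varphi(x_rx_r^*p_k)=q_r^{-2}A_{k+d_r}$. If $r=\tau(r)$, the operator $a_{-\alpha_r}$ is positive. So for every $r$, \eqref{EqZ2} gives $C_{rr}\leq(q_r^{-1}-q_r)^{-1}$, and hence
\[
A_{k+d_r}-A_k\leq\frac{q_r^2}{q_r^{-1}-q_r}\varphi(p_k).
\]
Since $\sum_k\varphi(p_k)=1$, the $A_k$ are bounded by a constant $A$. Writing $y_n=h_n(N)$, we have $b_n=x_r(h_n(N)-h_n(N-d_r))$. Therefore
\[
\varphi(b_n^*b_n)=\sum_{k\geq d_r}|h_n(k)-h_n(k-d_r)|^2A_k\leq\frac{d_r^2}{n^2}(n+d_r)A\longrightarrow0.
\]
Finally, $\varphi(b_nb_n^*)=q_r^{-2}\varphi(b_n^*b_n)$ by the formula for $\varphi$.
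\end{proof}

\section{Amplification to a type $I$ factor}

\subsection{The amplified quantum group}\label{SubsecAmp}

The torus $\Theta$ acts on $L^\infty_q(U)$ by the quantum group automorphisms
\[
U(\xi,\xi')\mapsto t(\Pi(\wt\xi'-\wt\xi))\,U(\xi,\xi').
\]
Let $w_t$ be the canonical unitaries in the crossed product. Declaring them grouplike, we obtain a locally compact quantum group $\bA$ with
\[
L^\infty(\bA)=L^\infty_q(U)\rtimes\Theta.
\]
This is a bicrossed product in which one action is trivial \cite{VV03}. We realize it on $L^2_q(U)\otimes\ell^2(\Lambda)$, with $L^\infty_q(U)$ acting on the first leg and $w_t(\xi_h\otimes\delta_\gamma)=t(\gamma)\,\xi_h\otimes\delta_\gamma$. A unitary representation of $\bA$ amounts to commuting unitary representations of $U_q$ and $\Lambda$. The group $T\times\Lambda$ is a closed subgroup of $\bA$.

Write $z_\gamma$ for the basis of $\C[\Lambda]$, and put
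\[
\sA=U_q(\mfu)\odot\C[\Lambda],\qquad \sJ=\Big(\bigoplus_\varpi B(V_\varpi)\Big)\odot\C[\Lambda],
\]
the direct sum being algebraic. These algebras pair with the elements $aw_t$, for $a\in\cO_q(U)$, through
\[
(Xz_\gamma)(aw_t)=X(a)\,t(\gamma)^{-1}.
\]
The pairing makes $\sA$ a Hopf $*$-algebra in which the $z_\gamma$ are central grouplike unitaries and
\[
\Delta(E_r)=E_r\otimes1+\widetilde K_r\otimes E_r,\qquad \widetilde K_r=K_{\alpha_r}z_{\Pi\alpha_r}.
\]
It also identifies $\sJ$ with a norm-dense subalgebra of $L^\infty(\bA)_*$, stable under $\bar f(c)=\overline{f(c^*)}$. Each $f\in\sJ$ is a finite sum of vector functionals of the form
\begin{equation}\label{EqVector}
c\mapsto\langle\zeta,c(\xi_h\otimes\delta_\gamma)\rangle.
\end{equation}

\subsection{Smooth elements}

Let $\delta\colon\sN\to\sN\vo L^\infty(\bA)$ be a coaction on a von Neumann algebra. For $f\in\sJ$ we write $f\rhd y=(\id\otimes f)\delta(y)$.

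\begin{Def}
Let $y\in\sN$ and $X\in\sA$. We call $y'\in\sN$ the \emph{$X$-derivative} of $y$, and write $y'=X\rhd y$, if
\[
f\rhd y'=(fX)\rhd y\qquad\textrm{for all }f\in\sJ.
\]
We call $y$ \emph{smooth} if it is a finite sum of weight vectors for $T$ and all its derivatives exist. The space of smooth elements is denoted by $\sN^\infty$.
\end{Def}

Derivatives are unique. They are preserved by normal equivariant linear maps, and by $\sigma$-weak limits of pairs $(y,y')$. For a finite sum of weight vectors, the derivatives along $K_\omega$ and $z_\gamma$ exist and are given by the action of $T\times\Lambda$. Moreover $X\rhd(X'\rhd y)=(XX')\rhd y$ whenever the left hand side exists. So to show that a subspace consists of smooth elements, it is enough to show that it is $\Lambda$-stable, spanned by weight vectors, and closed under $E_r$- and $E_r^*$-derivatives.

\begin{Lem}\label{LemSmooth}
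The space $\sN^\infty$ is an $\sA$-module $*$-algebra. It contains the span of $\sJ\rhd\sN$, which is $\sigma$-weakly dense in $\sN$.
\end{Lem}

\begin{proof}
The element $f\rhd y$ is smooth, with $X$-derivative $(Xf)\rhd y$. Density follows from the norm-density of $\sJ$ and the Podle\'s condition, which is automatic for coactions on von Neumann algebras \cite[Proposition 2.9]{KS15}.

Represent $\sN$ faithfully on a Hilbert space $\cK$ so that $\delta(y)=\cV(y\otimes1)\cV^*$ for a unitary representation $\cV$ of $\bA$. The algebra $\sA$ acts by bounded operators on each $U_q$-isotypical component of $\cK$. Let $\cK_\fin$ be the algebraic sum of these components. Let $\cK^\infty$ consist of the vectors $\sum_\varpi\zeta_\varpi$ with $\sum_\varpi\|X\zeta_\varpi\|^2<\infty$ for all $X\in\sA$. Covariance gives
\[
\langle\zeta,(f\rhd y)\zeta'\rangle=\langle f_{(1)}^*\zeta,yS(f_{(2)})\zeta'\rangle,\qquad \zeta,\zeta'\in\cK_\fin.
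\]
The right hand side involves only the components of $f$ at a finite set of $\varpi$, depending on $\zeta$ and $\zeta'$. It follows that $y'=X\rhd y$ if and only if
\begin{equation}\label{EqWeak}
\langle\zeta,y'\zeta'\rangle=\langle X_{(1)}^*\zeta,yS(X_{(2)})\zeta'\rangle\qquad\textrm{for all }\zeta,\zeta'\in\cK_\fin.
\end{equation}
Indeed, in one direction take for $f$ a large central projection, and in the other substitute $f_{(1)}^*\zeta$ and $S(f_{(2)})\zeta'$ in \eqref{EqWeak}.

If $y$ is smooth, \eqref{EqWeak} gives
\[
\langle X^*\zeta,y\zeta'\rangle=\langle\zeta,(X_{(1)}\rhd y)X_{(2)}\zeta'\rangle,
\]
and this extends to $\zeta'\in\cK^\infty$ by truncation. Hence $y\cK^\infty\subseteq\cK^\infty$ and $X\rhd y=X_{(1)}yS(X_{(2)})$ on $\cK^\infty$. With \eqref{EqWeak}, this shows that products and adjoints of smooth elements are smooth, and that
\[
X\rhd(yy')=(X_{(1)}\rhd y)(X_{(2)}\rhd y'),\qquad X\rhd y^*=(S(X)^*\rhd y)^*.\qedhere
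\]
\end{proof}

\subsection{The coaction on $B(\cH)$}

Let $v_t$ act on $H\otimes\delta_\gamma$ as the scalar $t(\gamma)$. These unitaries normalize $M\cong B(H)\vo L^\infty(\Theta)$ and translate the second factor, so they identify $M\rtimes\Theta$ with $B(\cH)$. As $\Ad v_t$ multiplies an element of weight $\chi$ in $\cO_q(Z)$ by $t(\Pi\chi)$, we have
\[
\delta_M\circ\Ad v_t=\Ad(v_t\otimes w_t)\circ\delta_M.
\]
Since $t\mapsto w_t$ is a multiple of the regular representation, implemented on a tensor leg commuting with $L^\infty_q(U)$ up to the given action, the pair $(\delta_M,v_t\otimes w_t)$ is the standard form of the crossed product. We obtain a coaction
\[
\delta\colon B(\cH)\to B(\cH)\vo L^\infty(\bA),\qquad \delta|_M=\delta_M,\quad \delta(v_t)=v_t\otimes w_t.
\]
Its restriction to $T$ is implemented by the weight grading, and $z_\gamma$ acts as $\Ad u_\gamma$.

\begin{Prop}\label{PropFinite}
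The elements $y$ of $\sF_0$ and of $\sF$ are smooth, with
\begin{equation}\label{EqFinite}
E_r\rhd y=x_ry-\kappa_ry\kappa_r^{-1}x_r,\qquad E_r^*\rhd y=x_r^*y-\kappa_r^*y(\kappa_r^*)^{-1}x_r^*.
\end{equation}
\end{Prop}

\begin{proof}
We treat $E_r$; the argument for $E_r^*$ is the same. For $m\in\sF_0$ put
\[
D(m)=x_rm-(K_{\alpha_r}\rhd m)x_r\in\sF_0.
\]
This agrees with \eqref{EqFinite}, because $m$ commutes with the $u_\gamma$. We claim that $\varphi\circ D=0$. If $m$ has weight $-\alpha_r$, this is \eqref{EqKMS}, and for other weights it follows from the $T$-invariance of $\varphi$.

For $b\in\cO_q(Z)$ we have $D(mb)=D(m)b+(K_{\alpha_r}\rhd m)(E_r\rhd b)$ by \eqref{EqInner}. Hence
\[
\varphi(D(m)b)=\varphi(m\,(S(E_r)\rhd b)).
\]
Let $f\in\bigoplus_\varpi B(V_\varpi)$. Invariance of $\varphi$ gives $\varphi((f\rhd m')b)=\varphi(m'(S(f)\rhd b))$ for all $m'\in M$, where in this proof $S$ is the antipode of $U_q(\mfu)$. Combining the two identities,
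\[
\varphi((f\rhd D(m))b)=\varphi(m\,(S(fE_r)\rhd b))=\varphi(((fE_r)\rhd m)b).
\]
As $\varphi$ is faithful, $\cO_q(Z)$ is dense and $\Lambda$ acts trivially on $M$, we conclude that $D(m)=E_r\rhd m$. So $\sF_0$ consists of smooth elements.

Let $\chi_\gamma=\int_\Theta t(\gamma)^{-1}v_t\,dt$ be the projection onto $H\otimes\delta_\gamma$. From $\delta(v_t)=v_t\otimes w_t$ we see that $\chi_\gamma$ is smooth with $E_r\rhd\chi_\gamma=0$. This agrees with \eqref{EqFinite}, as $x_r=\pi(x_r)\otimes u_{\Pi\alpha_r}$. The products $m\chi_\gamma$ span $\sF$, and both sides of \eqref{EqFinite} obey the same Leibniz rule. The result now follows from Lemma \ref{LemSmooth}.
\end{proof}

\section{The reflected quantum group and its smooth vectors}

\subsection{Reflection}

We use the following general result, which rests on \cite{DC11b}.

\begin{Theorem}[\cite{DC11a}]\label{TheoRefl}
Let $\delta$ be a right coaction of a locally compact quantum group $\bA$ on $B(\cH)$. Then there exist
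\begin{itemize}
\item a linking von Neumann algebra $\sL=(\sL_{ij})_{i,j=1,2}$ with corner units $1_1,1_2$ and $\sL_{11}=L^\infty(\bA)$,
\item a normal coassociative $*$-homomorphism $\Delta\colon\sL\to\sL\vo\sL$ with $\Delta(1_i)=1_i\otimes1_i$, extending the comultiplication of $\bA$, and
\item an element $\cG\in B(\cH)\vo\sL_{12}$ with $\cG\cG^*=1\otimes1_1$ and $\cG^*\cG=1\otimes1_2$,
\end{itemize}
such that $(\id\otimes\Delta)\cG=\cG_{12}\cG_{13}$ and $\delta(y)=\cG(y\otimes1_2)\cG^*$. Moreover, $(\sL_{22},\Delta)$ is a locally compact quantum group.
\end{Theorem}

We apply this to the coaction of the previous section, and write $\sL_{22}=L^\infty(\bH)$. Let $W\in B(\cE)\vo L^\infty(\bH)$ be a unitary representation of $\bH$ on a Hilbert space $\cE$. Then
\[
\delta(Y)=\cG_{13}W_{23}(Y\otimes1_2)W_{23}^*\cG_{13}^*
\]
is a coaction of $\bA$ on $B(\cH\otimes\cE)$. By taking corners for direct sums, we also obtain coactions on the spaces $B(\cH\otimes\cE,\cH\otimes\cE')$, compatible with products and adjoints. The formula shows that the following maps are equivariant:
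\begin{itemize}
\item $y\mapsto y\otimes1$ from $B(\cH)$ to $B(\cH\otimes\cE)$, which we use as an identification;
\item more generally, $Y\mapsto Y\otimes1_{\cE''}$ for any third representation $\cE''$, with tensor products given by $W_{13}W''_{23}$;
\item $Y\mapsto(1\otimes A)Y$, for $A$ an intertwiner.
\end{itemize}

We write $\sN(\cE)=B(\cH,\cH\otimes\cE)$. For $\eta\in\cE$, let $\theta_\eta\in\sN(\cE)$ be the operator $\xi\mapsto\xi\otimes\eta$. The $\theta_\eta$ are exactly the elements commuting with $B(\cH)$, so they are permuted by $T\times\Lambda$. This defines a unitary representation of $T\times\Lambda$ on $\cE$, which is natural for intertwiners and compatible with tensor products. We denote the action of $\gamma\in\Lambda$ by $\bu_\gamma$, and for $\omega\in\mfa$ we let $\bk_\omega$ act as $q^{(\omega,\chi)}$ on vectors of weight $\chi$. The $\bk_\omega$ and $\bu_\gamma$ commute with each other. Put
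\[
g_r=\bk_{\alpha_r}\bu_{\Pi\alpha_r}.
\]

\subsection{Smooth vectors}

\begin{Def}
A vector $\eta\in\cE$ is \emph{smooth} if $\theta_\eta y$ is smooth for all $y\in\sF$. We write $\cE^\infty$ for the space of smooth vectors, and $\sF(\cE)\cong\sF\odot\cE^\infty$ for the span of these $\theta_\eta y$.
\end{Def}

\begin{Lem}\label{LemDense}
The space $\sF(\cE)$ is the span of $\sF\cdot\sN(\cE)^\infty\cdot\sF$, and it is an $\sA$-submodule of $\sN(\cE)^\infty$. The space $\cE^\infty$ is dense in $\cE$, spanned by weight vectors, and stable under the $\bu_\gamma$.
\end{Lem}

\begin{proof}
For $Y\in\sN(\cE)^\infty$ and $\xi_1,\dots,\xi_4\in\cD$ we have
\[
\xi_1\xi_2^*\,Y\,\xi_3\xi_4^*=\theta_\eta\,\xi_1\xi_4^*,\qquad \eta=(\xi_2^*\otimes1)Y\xi_3.
\]
The left hand side is smooth by Lemma \ref{LemSmooth} and Proposition \ref{PropFinite}. As $\xi_1$ and $\xi_4$ are arbitrary, $\eta$ is smooth. These vectors span a dense subspace, since $\sN(\cE)^\infty$ is $\sigma$-weakly dense. Conversely, $\theta_\eta y=y'(\theta_\eta y)y'$ for a suitable $y'\in\sF$. The Leibniz rule now shows that $\sF(\cE)$ is a submodule, and the remaining claims follow by applying $K_\omega$ and $z_\gamma$.
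\end{proof}

We view elements of $\sF(\cE)$ as maps $\cD\to\cD\odot\cE^\infty$. On them,
\[
K_\omega\rhd Y=(k_\omega\otimes\bk_\omega)Yk_{-\omega},\qquad z_\gamma\rhd Y=(u_\gamma\otimes\bu_\gamma)Yu_{-\gamma}.
\]
In particular, the commuting operators $\sigma_r=\widetilde K_r\rhd{}$ and $\sigma_r'=\widetilde K_r^*\rhd{}$ are given by
\begin{equation}\label{EqSigma}
\sigma_r(Y)=(\kappa_r\otimes g_r)Y\kappa_r^{-1},\qquad \sigma_r'(Y)=(\kappa_r^*\otimes g_r^*)Y(\kappa_r^*)^{-1}.
\end{equation}

\begin{Prop}\label{PropGen}
There are unique linear operators $e_r,e_r^*$ on $\cE^\infty$ such that, with
\[
\hat x_r=x_r\otimes1+\kappa_r\otimes e_r,\qquad \hat x_r^*=x_r^*\otimes1+\kappa_r^*\otimes e_r^*,
\]
one has for all $Y\in\sF(\cE)$
\begin{equation}\label{EqHat}
E_r\rhd Y=\hat x_rY-\sigma_r(Y)x_r,\qquad E_r^*\rhd Y=\hat x_r^*Y-\sigma_r'(Y)x_r^*.
\end{equation}
Moreover, $\langle e_r^*\eta,\eta'\rangle=\langle\eta,e_r\eta'\rangle$ for $\eta,\eta'\in\cE^\infty$.
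\end{Prop}

\begin{proof}
Put $R(Y)=E_r\rhd Y-x_rY+\sigma_r(Y)x_r$. The Leibniz rule and \eqref{EqFinite} give
\[
R(yYy')=\kappa_ry\kappa_r^{-1}R(Y)y',\qquad y,y'\in\sF.
\]
So $\kappa_r^{-1}R$ is an $\sF$-bimodule endomorphism of $\sF\odot\cE^\infty$, and is therefore of the form $\id\otimes e_r$. The operator $e_r^*$ is obtained in the same way.

For adjointness, take $Y,Y''\in\sF(\cE)$ and put $Y'=\sigma_r'(Y'')$. The rules in Lemma \ref{LemSmooth} give $\sigma_r(Y'^*)=Y''^*$ and
\[
E_r\rhd(Y'^*Y)=-(E_r^*\rhd Y'')^*Y+Y''^*(E_r\rhd Y).
\]
Since $Y'^*Y\in\sF$, the left hand side equals $x_rY'^*Y-Y''^*\sigma_r(Y)x_r$. Inserting \eqref{EqHat} on the right, we are left with
\[
(\hat x_r^*Y'')^*Y=Y''^*\hat x_rY.
\]
Subtracting the same identity for $x_r\otimes1$ proves the claim.
\end{proof}

\subsection{Relations and tensor products}

\begin{Prop}\label{PropRel}
The following identities hold on $\cE^\infty$, as does \eqref{EqR3}:
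\begin{gather}
\bk_\omega e_r=q^{(\omega,(1-\Pi)\alpha_r)}e_r\bk_\omega,\qquad \bu_\gamma e_r=q^{(\gamma,\alpha_r)}e_r\bu_\gamma,\label{EqS1}\\
e_re_s^*-q^{-(\alpha_r,\tau\beta_s)}e_s^*e_r=\delta_{r,\tau(s)}\frac{g_rg_s^*-1}{q_r-q_r^{-1}}.\label{EqS2}
\end{gather}
\end{Prop}

\begin{proof}
On $\sF(\cE)$ we write \eqref{EqHat} as $E_r=A_r+B_r$ and $E_r^*=A_r'+B_r'$. Here $A_r$ and $A_r'$ are left multiplication by $\hat x_r$ and $\hat x_r^*$, while
\[
B_r(Y)=-\sigma_r(Y)x_r,\qquad B_r'(Y)=-\sigma_r'(Y)x_r^*.
\]

The operators $E_r$, $B_r$ and left multiplication by $x_r$ all commute with $z_\gamma$ and have weight $\alpha_r$ with respect to the $K_\omega$. The same then holds for left multiplication by $\kappa_r\otimes e_r$. Since
\[
k_\omega\kappa_r=q^{(\omega,\Pi\alpha_r)}\kappa_rk_\omega,\qquad u_\gamma\kappa_r=q^{-(\gamma,\alpha_r)}\kappa_ru_\gamma,
\]
this proves \eqref{EqS1}. It also shows that
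\begin{equation}\label{EqAB}
B_sA_r=q^{(\alpha_r,\alpha_s)}A_rB_s,\qquad B_s'A_r=q^{(\alpha_r,\alpha_s)}A_rB_s',\qquad B_rA_s'=q^{-(\alpha_r,\alpha_s)}A_s'B_r.
\end{equation}

Next we consider the Serre relations. We have
\[
B_{r_1}\cdots B_{r_n}(Y)=(-1)^nq^{\sum_{i<j}(\alpha_{r_i},\alpha_{r_j})}\,\sigma_{r_1}\cdots\sigma_{r_n}(Y)\,x_{r_n}\cdots x_{r_1}.
\]
The scalar does not depend on the order of the indices, and reversing all words changes $\Se_{rs}$ only by a sign. Hence $\Se_{rs}(x)=0$ implies $\Se_{rs}(B)=0$. From $\Se_{rs}(E)=0$, \eqref{EqAB} and \eqref{EqPrim} we obtain $\Se_{rs}(\hat x)=0$. As $\kappa_sx_r=q^{(\alpha_r,\alpha_s)}x_r\kappa_s$, a second application of \eqref{EqPrim} gives $\Se_{rs}(\kappa\otimes e)=0$. By \eqref{EqKappa2}, this is \eqref{EqR3}.

Finally, put $\hat C_{rs}=\hat x_r\hat x_s^*-q^{-(\alpha_r,\alpha_s)}\hat x_s^*\hat x_r$. In the second relation of \eqref{EqUq} the mixed terms cancel by \eqref{EqAB}. Since $\widetilde K_r\widetilde K_r^*=K_{2\alpha_r}$, what remains is
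\[
\hat C_{rs}Y-\sigma_r\sigma_s'(Y)\,C_{rs}=\delta_{rs}\frac{\sigma_r\sigma_r'(Y)-Y}{q_r-q_r^{-1}}.
\]
Using \eqref{EqZ2}, \eqref{EqKappa1} and \eqref{EqSigma}, we find
\[
\hat C_{rs}-C_{rs}\otimes1=\delta_{r,\tau(s)}\frac{\kappa_r\kappa_s^*\otimes(g_rg_s^*-1)}{q_r-q_r^{-1}}.
\]
On the other hand, expanding $\hat C_{rs}$ shows that the left hand side equals
\[
\kappa_r\kappa_s^*\otimes e_re_s^*-q^{-(\alpha_r,\alpha_s)}\kappa_s^*\kappa_r\otimes e_s^*e_r.
\]
Now \eqref{EqS2} follows from \eqref{EqKappa2} and \eqref{EqBeta}.
\end{proof}

\begin{Prop}\label{PropTensor}
We have $\cE^\infty\odot\cE'^\infty\subseteq(\cE\otimes\cE')^\infty$. On this subspace $e_r$ acts as $e_r\otimes1+g_r\otimes e_r$, and $e_r^*$ as $e_r^*\otimes1+g_r^*\otimes e_r^*$. On the trivial representation, $e_r=e_r^*=0$.
\end{Prop}

\begin{proof}
Let $Y=\theta_\eta y\in\sF(\cE)$ and $Y'=\theta_{\eta'}y'\in\sF(\cE')$. Then $Y''=(Y\otimes1)Y'=\theta_{\eta\otimes\eta'}yy'$ is a product of smooth elements, so $\eta\otimes\eta'$ is smooth. In
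\[
E_r\rhd Y''=((E_r\rhd Y)\otimes1)Y'+(\sigma_r(Y)\otimes1)(E_r\rhd Y')
\]
we insert \eqref{EqHat}. The two terms containing $\sigma_r(Y)x_r$ cancel. As $\sigma_r(Y)\kappa_r=(\kappa_r\otimes g_r)Y$, we obtain
\[
E_r\rhd Y''=\big(x_r\otimes1\otimes1+\kappa_r\otimes(e_r\otimes1+g_r\otimes e_r)\big)Y''-\sigma_r(Y'')x_r.
\]
The computation for $e_r^*$ is the same. The last statement is Proposition \ref{PropFinite}.
\end{proof}

\subsection{Intertwiners}

The operators $e_r$ and $e_r^*$ are closable by Proposition \ref{PropGen}. We now show that no information is lost by passing to them.

\begin{Theorem}\label{TheoInt}
For $A\in B(\cE)$, the following are equivalent.
\begin{enumerate}
\item $A$ is an intertwiner of $W$.
\item $A$ commutes with $T\times\Lambda$, preserves $\cE^\infty$, and commutes there with all $e_r$ and $e_r^*$.
\item $A$ commutes with $T\times\Lambda$, and $A\bar e\subseteq\bar eA$ for the closures $\bar e$ of all $e_r$ and $e_r^*$.
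\end{enumerate}
\end{Theorem}

\begin{proof}
Put $\tilde A=1\otimes A$. If (1) holds, then $Y\mapsto\tilde AY$ is normal and equivariant, which gives (2). Clearly (2) implies (3). Assume (3). We first show that
\begin{equation}\label{EqComm}
\tilde AY\textrm{ has }E_r\textrm{-derivative }\tilde A(E_r\rhd Y)\qquad\textrm{for all }Y\in\sN(\cE)^\infty.
\end{equation}

\textbf{Step 1}: \eqref{EqComm} holds for $Y\in\sF(\cE)$.

Let $Y=\theta_\eta y$ with $\eta$ a weight vector. Choose $\eta_i\in\cE^\infty$ with $\eta_i\to A\eta$ and $e_r\eta_i\to Ae_r\eta$. As $e_r$ is homogeneous, we may take the $\eta_i$ of the same weight as $\eta$, and then also $g_r\eta_i\to Ag_r\eta$. By \eqref{EqHat}, we have in norm
\[
\theta_{\eta_i}y\to\tilde AY,\qquad E_r\rhd(\theta_{\eta_i}y)\to\tilde A(E_r\rhd Y).
\]

\textbf{Step 2}: for $f\in\sJ$ there is a constant $c_f$ such that, for $Y\in\sN(\cE)$ and $m\in M$,
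\begin{equation}\label{EqEst}
\|f\rhd(Ym)\|\leq c_f\|Y\|\,\varphi(m^*m)^{1/2},\qquad \|f\rhd(mY)\|\leq c_f\|Y\|\,\varphi(mm^*)^{1/2}.
\end{equation}

We may assume that $f$ is as in \eqref{EqVector}. Let $\psi$ be the vector state of $\xi_h\otimes\delta_\gamma$, which restricts to the Haar state on $L^\infty_q(U)$. By the Cauchy--Schwarz inequality and ergodicity of $\delta_M$,
\[
\|f\rhd(Ym)\|^2\leq\|\zeta\|^2\,\|(\id\otimes\psi)\delta(m^*Y^*Ym)\|\leq\|\zeta\|^2\,\|Y\|^2\,\varphi(m^*m).
\]
The second estimate follows by applying the same argument to the adjoint, using $\bar f$.

\textbf{Step 3}: \eqref{EqComm} holds in general.

For $F\subseteq\Lambda$ finite, put $y=y_n\sum_{\gamma\in F}\chi_\gamma\in\sF$. With $b_n$ as in Lemma \ref{LemCut}, we have $E_r\rhd y=b_n\sum_{\gamma\in F}\chi_\gamma$. Apply Step 1 to $yYy$, expand its derivative by the Leibniz rule, and let $F$ increase to $\Lambda$. This gives, for $f\in\sJ$,
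\[
(fE_r)\rhd(y_n\tilde AYy_n)=f\rhd\big(b_n\tilde AYy_n+y_n\tilde A(E_r\rhd Y)y_n+y_n\tilde A\sigma_r(Y)b_n\big).
\]
As $n\to\infty$, the first and last terms on the right contribute zero, by \eqref{EqEst} and Lemma \ref{LemCut}. The other terms converge $\sigma$-weakly, and we obtain \eqref{EqComm}.

The same proof applies to $E_r^*$, since $E_r^*\rhd y_n=-b_n^*$. For $K_\omega$ and $z_\gamma$ the analogue of \eqref{EqComm} holds by assumption. Hence $\tilde AY$ is smooth whenever $Y$ is, and $X\rhd(\tilde AY)=\tilde A(X\rhd Y)$ for all $X\in\sA$.

\textbf{Step 4}: conclusion.

Let $Y=f_0\rhd Y_0$ with $f_0\in\sJ$, and let $f,f'\in\sJ$. Choose $X\in\sA$ which agrees with $f$ at the finitely many $\varpi$ where $f_0$ or $f'$ is non-zero. Then
\[
f'\rhd(f\rhd(\tilde AY))=(f'X)\rhd(\tilde AY)=f'\rhd(\tilde A(X\rhd Y))=f'\rhd(\tilde A(f\rhd Y)).
\]
So $\delta(\tilde AY)=(\tilde A\otimes1)\delta(Y)$ for these $Y$, and then for all $Y\in\sN(\cE)$ by Lemma \ref{LemSmooth}. Taking $Y=\theta_\eta$ and cancelling $\cG$, we find that $A\otimes1$ commutes with $W$.
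\end{proof}

\section{The quantum group $\bG$}

\subsection{Dividing out a central subgroup}

The Cartan part of $\bH$ is too large. Put
\[
P_0=P\cap\Ker\Pi,\qquad C=\{t\in T\mid t\textrm{ is annihilated by }P_0\}.
\]
The lattice $P_0$ spans $\Ker\Pi$. We write $t_\cE$ for the action of $t\in T$ on a representation $\cE$ of $\bH$. By \eqref{EqS1}, the operator $e_r$ has weight $(1-\Pi)\alpha_r\in P_0$. So by Theorem \ref{TheoInt}, $t_\cE$ is an intertwiner for each $t\in C$.

\begin{Prop}\label{PropQuot}
There is a locally compact quantum group $\bG$ with $L^\infty(\bG)\subseteq L^\infty(\bH)$, the comultiplication being the restricted one, whose unitary representations are exactly those of $\bH$ with all weights in $P_0$.
\end{Prop}

\begin{proof}
Let $\cV$ be the right regular representation of $\bH$ on $L^2=L^2(\bH)$, so that $\Delta(a)=\cV(a\otimes1)\cV^*$. For any representation $W$ on $\cE$ we have $\cV_{23}W_{12}=W_{12}W_{13}\cV_{23}$. Thus $W$ is an intertwiner from $\cE\otimes L^2$ to a multiple of $L^2$. By naturality,
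\[
(1\otimes t_{L^2})W=W(t_\cE\otimes t_{L^2}).
\]
For $t\in C$, the maps $\vartheta_t=\Ad t_{L^2}$ therefore satisfy
\begin{equation}\label{EqTransl}
(\id\otimes\vartheta_t)W=W(t_\cE\otimes1)=(t_\cE\otimes1)W.
\end{equation}
Taking $W=\cV$, we see that $\vartheta$ is an action of the compact group $C$ on $L^\infty(\bH)$ with
\[
\Delta\vartheta_t=(\vartheta_t\otimes\id)\Delta=(\id\otimes\vartheta_t)\Delta.
\]

Let $L^\infty(\bG)$ be the fixed point algebra. Then $\Delta$ maps $L^\infty(\bG)$ into $L^\infty(\bG)\vo L^\infty(\bG)$. The last identity also shows that the left and right Haar weights of $\bH$ are $\vartheta$-invariant. By averaging over $C$, their restrictions to $L^\infty(\bG)$ are semifinite, and they are still normal, faithful and invariant. So $\bG$ is a locally compact quantum group. By \eqref{EqTransl}, $W$ lies in $B(\cE)\vo L^\infty(\bG)$ if and only if $C$ acts trivially on $\cE$.
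\end{proof}

Let $\cE$ be a unitary representation of $\bG$. As its weights lie in $\Ker\Pi$, we have $\bk_\omega=\bk_{(1-\Pi^t)\omega}$. Put
\[
L_{\mu+\gamma}=\bk_\mu\bu_\gamma,\qquad \mu\in(1-\Pi^t)P,\quad \gamma\in\Lambda.
\]
Then $g_r=L_{\beta_r}$, and $g_rg_{\tau(r)}^*=L_{2\alpha_r}$ by \eqref{EqBeta}. Propositions \ref{PropGen} and \ref{PropRel} now say that $\cE^\infty$ is a $*$-representation of $\sU$. The operators $L_\mu$ separate the weight spaces of $\cE$, so a bounded operator commutes with their closures if and only if it commutes with $T\times\Lambda$.

\subsection{Faithfulness}

\begin{Lem}\label{LemReg}
There is a unitary representation of $\bG$ in which $L_\mu\neq1$ for all non-zero $\mu\in\Gamma$.
\end{Lem}

\begin{proof}
Take a normal unital representation of $B(\cH)$ which is covariant for a unitary representation $\cV$ of $\bA$, for example the regular one. Write its Hilbert space as $\cK=\cH\otimes\cH'$, with $B(\cH)$ acting on the first leg. Then $\cG_{13}^*\cV$ commutes with $B(\cH)$, so
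\[
\cV=\cG_{13}\cG'_{23}
\]
for some $\cG'\in B(\cH')\vo\sL_{21}$. This element is unitary in the same sense as $\cG$, and it satisfies $(\id\otimes\Delta)\cG'=\cG'_{12}\cG'_{13}$.

Let $\cV'$ be the regular representation of $\bA$, on $\cK'=L^2_q(U)\otimes\ell^2(\Lambda)$. Then
\[
W=\cG'_{14}\cV'_{24}\cG_{34}
\]
is a unitary representation of $\bH$ on $\cE=\cH'\otimes\cK'\otimes\cH$. The coaction on $\sN(\cE)=B(\cH,\cK\otimes\cK'\otimes\cH)$ is the tensor product of $\cV$, $\cV'$ and the coaction on $B(\cH)$.

For $g\in T\times\Lambda$, let $g_\cH$ be the unitary implementing the action of $g$ on $B(\cH)$. Then $g$ acts on $\cK$ as $g_\cH\otimes g_{\cH'}$ for a unitary $g_{\cH'}$, and hence on $\cE$ as $g_{\cH'}\otimes g_{\cK'}\otimes g_\cH$. So as a representation of $T\times\Lambda$, the space $\cE$ is a tensor product of $\cK'$ with a non-zero unitary representation. Since $\cK'$ contains the regular representation of $T\times\Lambda$, so does $\cE$. The $C$-fixed part of $\cE$ is then a representation of $\bG$ in which every weight of $P_0$ occurs and which contains the regular representation of $\Lambda$.

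Suppose that $\bk_\mu\bu_\gamma=1$ on it, with $\mu\in(1-\Pi^t)P$. By polar decomposition, $\gamma=0$ and $\mu$ is orthogonal to $\Ker\Pi$. As $\mu$ is also orthogonal to $\mfa^{-\tau}$, it vanishes.
\end{proof}

\begin{Prop}\label{PropFaith}
The algebra $\sU$ acts faithfully on $L^2(\bG)^\infty$.
\end{Prop}

\begin{proof}
Let $\sI$ be the intersection of the annihilators of all $\cE^\infty$, for $\cE$ a unitary representation of $\bG$. By Proposition \ref{PropTensor} it is a bi-ideal. Lemmas \ref{LemBiIdeal} and \ref{LemReg} show that $\sI=0$.

Now let $\sI'$ be the annihilator of $L^2(\bG)^\infty$, and take $X\in\sI'$. For any $\cE$, the representation $L^2(\bG)\otimes\cE$ is a multiple of $L^2(\bG)$. Since intertwiners restrict to module maps, $X$ kills its smooth vectors. So $\Delta(X)$ kills $L^2(\bG)^\infty\odot\cE^\infty$ for all $\cE$. As $\sI=0$, it follows that $\Delta(X)\in\sI'\odot\sU$, and therefore
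\[
\varepsilon(X)1=X_{(1)}S(X_{(2)})\in\sI'.
\]
Hence $\varepsilon$ vanishes on $\sI'$, and $X=\varepsilon(X_{(1)})X_{(2)}=0$.
\end{proof}

\subsection{The main theorem}

\begin{Theorem}\label{TheoMain}
Let $\tau$ be an involution of the Dynkin diagram of $\mfu$, let $\Pi$ be an integral projection, and let $0<q<1$. Then there is a locally compact quantum group $\bG$, and for each unitary representation $\cE$ of $\bG$ a $*$-representation of $U_q^\Pi(\mfg_\tau)$ on a dense subspace $\cE^\infty$, such that the following holds.
\begin{enumerate}
\item A bounded operator $\cE\to\cE'$ is an intertwiner if and only if it restricts to a module map $\cE^\infty\to\cE'^\infty$.
\item The space $\cE^\infty\odot\cE'^\infty$ is a submodule of $(\cE\otimes\cE')^\infty$, on which $U_q^\Pi(\mfg_\tau)$ acts through its comultiplication. The trivial representation gives the counit.
\item The module $L^2(\bG)^\infty$ is faithful. The closures of the $e_r$, $e_r^*$ and $L_\mu$ on it are affiliated with the group von Neumann algebra $L(\bG)$, and generate it.
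\end{enumerate}
\end{Theorem}

\begin{proof}
We take $\bG$ from Proposition \ref{PropQuot}. Density is part of Lemma \ref{LemDense}. Statement (1) is Theorem \ref{TheoInt} applied to $\cE\oplus\cE'$, and (2) is Proposition \ref{PropTensor}. Faithfulness is Proposition \ref{PropFaith}. Finally, by Theorem \ref{TheoInt} the bounded operators commuting with the closures of the generators are exactly the intertwiners of the regular representation. These form the commutant of $L(\bG)$.
\end{proof}

\begin{Cor}
If $\tau\neq\id$, then $\bG$ is not compact, and $e_r$ is unbounded on $L^2(\bG)$ for each $r\neq\tau(r)$.
\end{Cor}

\begin{proof}
Conjugation by the unitary $L_{\varpi_r-\varpi_{\tau(r)}}$ multiplies $e_r$ by $q_r\neq1$. So in each representation $e_r$ is zero or unbounded, and by Proposition \ref{PropFaith} it is not zero in the regular one. In particular, the regular representation is not a direct sum of finite-dimensional ones.
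\end{proof}

\section{Examples}

\subsection{The Lie algebras $\mathfrak{so}(2n-1,1)$}

Let $\mfu$ be of type $D_n$ with $n\geq3$, and let $\tau$ interchange the last two vertices. Then
\[
\tfrac12(\alpha_{n-1}-\alpha_n)=\varpi_{n-1}-\varpi_n\in\Lambda,
\]
so the orthogonal projection $\Pi=\frac12(1-\tau)$ is integral. For this choice $\phi=0$ and $\beta_r=\alpha_r$. Theorem \ref{TheoMain} thus integrates the one-parameter Drinfeld--Jimbo algebra $U_q(\mathfrak{so}(2n-1,1))$, whose $*$-structure is
\[
L_\mu^*=L_{\tau\mu},\qquad e_r^*=f_{\tau(r)}L_{\alpha_{\tau(r)}}.
\]
For $n=3$ this is $U_q(\mathfrak{sl}(2,\mathbb H))$.

\subsection{The Lie algebras $\mathfrak{sl}(2n+1,\R)$, $\mathfrak{sl}(n,\mathbb H)$ and $\mathfrak e_{6(-26)}$}

For the non-trivial involution in type $E_6$, or in type $A_l$ with $l\neq3$, the orthogonal projection is not integral, and we use \eqref{EqPiEx}. This gives locally compact quantum groups for real forms of arbitrarily large real rank.

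We return to $\mathfrak{sl}(3,\R)$, with $(\alpha_r,\alpha_r)=2$ and $I^*=\{1\}$. One finds
\[
\phi\alpha_1=-\varpi_2,\qquad \phi\alpha_2=\varpi_1,\qquad \beta_1=2\varpi_1-2\varpi_2,\qquad \beta_2=2\varpi_2.
\]
The relations \eqref{EqR1} and \eqref{EqR2} become those displayed in the introduction, while \eqref{EqR3} reads
\[
e_1^2e_2-(1+q^{-2})e_1e_2e_1+q^{-2}e_2e_1^2=0,\qquad e_2^2e_1-(1+q^2)e_2e_1e_2+q^2e_1e_2^2=0.
\]
Here $\cO_q(Z)$ has the highest weight representations computed explicitly in the appendix of \cite{DC20}.

\end{document}
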